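\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

\title{Which random walk trails can be detected in a random scenery?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

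\begin{abstract}
The vertices of a graph carry i.i.d.\ labels, and a random walker resamples the labels on its path from another law. When can this be detected? Berger and Peres found the answer on $\Z^d$ for simple random walk and for nearest-neighbor walks with a drift. We give a necessary and sufficient condition for every walk with a finite moment of some positive order, on $\Z^d$ and on every transitive graph of polynomial growth. The moment assumption cannot be dropped. On all other transitive graphs, every invariant doubly stochastic walk can hide its trail. In particular, a walk with bounded steps on a Cayley graph is always detectable if and only if the growth is polynomial and either its degree is at most three or the walk has no drift.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be an infinite, connected, locally finite graph with vertex set $V$ and root $o$, and let $H$ be a transitive group of automorphisms of $G$. By a {\bf walk} we mean a Markov chain $X$ on $V$, started at $o$, whose kernel $M$ is $H$-invariant. Jumps of any length are allowed. We always assume that the pairs $\{x,y\}$ with $M(x,y)+M(y,x)>0$ connect $V$. For a random walk on a group, this says that the possible steps generate the group. The set of visited vertices is denoted $[X]$.

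Let $\mu\ne\nu$ be probability measures of full support on a finite set $\Omega$. The original scenery and the perturbed scenery have the laws
\[
P=\mu^V,\qquad Q=\E\, Q_X,\qquad\text{where } Q_X=\nu^{[X]}\times\mu^{V\setminus[X]}.
\]
Berger and Peres \cite{BP} asked when an observer who sees only the scenery can tell $P$ from $Q$. We measure the strength of the perturbation by $\zeta=\sum_{a\in\Omega}\nu(a)^2/\mu(a)>1$. The trail is {\bf always visible} if $P$ and $Q$ are singular for all $\mu\neq\nu$. It {\bf can be hidden} if there is $\eps>0$ such that $P$ and $Q$ are mutually absolutely continuous whenever $\zeta<1+\eps$.

\subsection{The Euclidean lattice}
By \cite[Theorem 1.2]{BP}, the trail of simple random walk on $\Z^d$ is always visible, and that of a nearest-neighbor walk with nonzero mean can be hidden exactly when $d\ge4$. Our first theorem gives the general rule behind these two cases.

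\begin{theorem}\label{thm:zd}
Let $X$ be a random walk on $\Z^d$ whose steps generate $\Z^d$ as a group, and let $\varphi$ be the characteristic function of $X_1$.
\begin{enumerate}
\item Assume that $\E|X_1|^\alpha<\infty$ for some $\alpha>0$. If
\[
\text{\rm (a)}\ \ \E\, e^{\langle\theta,X_1\rangle}<1\text{ for some }\theta\in\R^d,
\qquad
\text{\rm (b)}\ \int_{[-\pi,\pi]^d}\frac{dt}{|1-\varphi(t)|^2}<\infty,
\]
then the trail can be hidden. If either condition fails, it is always visible.
\item If $\E|X_1|^2<\infty$, then {\rm (b)} may be replaced by the condition $d\ge4$.
\item For every $d\ge1$ and $\beta\in(0,1)$ there is a symmetric walk with $\E\exp\big((\log(1+|X_1|))^\beta\big)<\infty$ whose trail can be hidden, although {\rm (a)} fails.
\end{enumerate}
\end{theorem}

Thus a nonzero mean is not the decisive property. If $\prob(X_1=x)\asymp e^{-\sqrt{|x|}}$, then (a) fails, and the trail is always visible in every dimension, whatever the mean.

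\medskip\noindent{\bf Remark.} For walks on $\Z$ with positive steps, (a) is automatic, and the criterion (b) is due to Harris and Keane \cite{HK}.

\subsection{General graphs}
Let $B(r)$ be the ball of radius $r$ about $o$ and let $\vol(r)=|B(r)|$. Define the Green function, the spectral radius and the mean number of intersections by
\[
\GG(x,y)=\sum_{n\ge0}M^n(x,y),\qquad
\rho=\limsup_{n\to\infty}M^n(o,o)^{1/n},\qquad
\II=\sum_{x\in V}\GG(o,x)^2 .
\]
Recall that $M$ is doubly stochastic if $\sum_xM(x,y)=1$. This holds for simple random walk and for every random walk on a group.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Let $G$ have polynomial growth, and assume $\E\dist(o,X_1)^\alpha<\infty$ for some $\alpha>0$. If $\rho<1$ and $\II<\infty$, the trail can be hidden. Otherwise it is always visible.
\item If $\vol(r)\asymp r^d$, $\E\dist(o,X_1)^2<\infty$ and $\rho<1$, then $\II<\infty$ if and only if $d\ge4$.
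\item If $G$ does not have polynomial growth and $M$ is doubly stochastic, the trail can be hidden.
\end{enumerate}
\end{theorem}

For simple random walk, part (3) was proved in \cite[Theorem 1.3]{BP} on nonamenable graphs and on Cayley graphs where the speed is positive. Double stochasticity cannot be omitted: on a regular tree, the walk that always moves towards a fixed end has a deterministic trail.

A {\bf height function} is a map $h:V\to\R$ with $h(o)=0$ and $h(\gamma x)-h(\gamma y)=h(x)-h(y)$ for all $\gamma\in H$ and $x,y\in V$. For a group acting on itself, these are the homomorphisms to $\R$. The walk {\bf has a drift} if $\E h(X_1)\ne0$ for some height function $h$.

\begin{corollary}\label{cor:bounded}
Let $M$ be doubly stochastic, with bounded steps. If $G$ has polynomial growth, and either its degree is at most $3$ or the walk has no drift, then the trail is always visible. In all other cases it can be hidden. In particular, the trail of simple random walk on a transitive graph is always visible if and only if the graph has polynomial growth.
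\end{corollary}

Two of the implications need no assumption on the graph or on the walk.

\begin{theorem}\label{thm:any}
\begin{enumerate}
\item If $\II=\infty$, the trail is always visible.
\item If $\rho<1$ and $\II<\infty$, then the number of vertices common to two independent paths has an exponential tail. The trail can be hidden, and $dQ/dP\in L^2(P)$ for $\zeta$ close to $1$.
\end{enumerate}
\end{theorem}

For nearest-neighbor walks with a drift on $\Z^d$, $d\geq4$, the exponential tail is a special case of a theorem of Bolthausen and Sznitman \cite[Theorem 2.4]{BS}.

The walks not classified by these theorems have $\rho=1$ and $\II<\infty$, and either are not doubly stochastic, or live on a graph of polynomial growth and have no finite moment of positive order. We do not have an explicit criterion for them.

\subsection{Structure of the paper}
Section \ref{sec:int} contains the proof of Theorem \ref{thm:any}. Section \ref{sec:poly} treats polynomial growth, and Section \ref{sec:hide} proves the third parts of Theorems \ref{thm:zd} and \ref{thm:main}. A lower bound on superpolynomial growth, needed there, is established in Section \ref{sec:gap}.

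\medskip\noindent{\bf Remark.} The first explicit bound of that kind, due to Shalom and Tao \cite{ST}, is too weak for our purpose. For Cayley graphs, a sufficient bound is obtained in the recent preprint \cite{QAG}, which also reports the stronger bound $\exp(c(\log R)^2)$ from companion work using random walks. We include a proof because we need all transitive graphs, and we claim no improvement of the growth gap. The proof combines Ozawa's method \cite{Oz} with the commutator argument of \cite{ST}.

\section{Intersections of two paths}\label{sec:int}

We make three harmless normalizations. First, we replace $H$ by its closure in $\Aut(G)$. Second, we replace $M$ by $(I+M)/2$, which affects neither the law of $[X]$ nor our hypotheses. Third, finitely many $H$-orbits of pairs with $M(x,y)+M(y,x)>0$ already connect $V$, and we take these pairs as the edges of $G$. This changes distances by a bounded factor.

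For each $y\in V$ fix an element of $H$ mapping $o$ to $y$. Using these elements as increments, we can write $X_n=g_1\cdots g_no$, where the $g_i$ are i.i.d.\ and lie in a countable subgroup $H_1\le H$. Throughout, $X'$ is an independent copy of $X$, and $c,C$ are positive constants that may change from line to line.

\subsection{A dichotomy and a second moment criterion}
The next lemma is a version of Proposition 1.1 and of the second moment lemmas of \cite{BP}.

\begin{lemma}\label{lem:basic}
The measures $P$ and $Q$ are singular or mutually absolutely continuous. The latter holds if $\E[\zeta^{|[X]\cap[X']|}\mid X]<\infty$ with positive probability. If $\E\,\zeta^{|[X]\cap[X']|}<\infty$, then also $dQ/dP\in L^2(P)$.
\end{lemma}

\begin{proof}
Suppose that $P(A)=0<Q(A)$. Enlarge $A$ to be invariant under $H_1$ and under changes of finitely many labels; it remains $P$-null. By Kolmogorov's law, $Q_X(A)\in\{0,1\}$. This value is unchanged if $[X]$ is moved by an element of $H_1$ or altered in finitely many vertices. So $\{Q_X(A)=1\}$ is a tail event for $(g_i)$, and $Q(A)=1$.

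Let $L_n$ be the density of $Q$ with respect to $P$ on finite sets $V_n\uparrow V$. If $Q\ll P$, then $\{\liminf L_n>0\}$ has positive $P$-probability. It is a tail event, since changing one label changes $L_n$ by a bounded factor. Hence $P\ll Q$.

Finally, $\int L_n\,dQ_X=\E[\zeta^{|[X]\cap[X']\cap V_n|}\mid X]$. Under the first moment hypothesis of the lemma, Fatou's lemma gives $Q(\liminf L_n<\infty)>0$, which excludes singularity. Averaging the identity over $X$ computes $\int L_n^2\,dP$ and gives the last assertion.
\end{proof}

\subsection{Infinitely many intersections}
We combine a linear test, as in \cite{HK,BP}, with a second moment estimate for transitive chains, as in \cite{LPS}.

\begin{proof}[Proof of part (1) of Theorem \ref{thm:any}]
A recurrent walk visits every vertex, so assume transience. Put $u_n(x)=\sum_{t<n}M^t(o,x)$ and $I_n=\sum_xu_n(x)^2$, so that $I_n\to\infty$. By Cauchy--Schwarz and transitivity, $Y_n=\sum_{t<n}u_n(X_t)$ has mean at most $I_n$ from every starting point. The Markov property then gives $\E Y_n^2\le2I_n^2$. Let $Y_n'\le Y_n$ be the sum of $u_n$ over the distinct vertices visited before time $n$. Since $\E Y_n'\ge I_n/\GG(o,o)$, we get $\prob(Y'_n\ge cI_n)\ge c$.

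Choose $a\in\Omega$ with $\nu(a)>\mu(a)$, and for a scenery $\omega$ let
\[
U_n=\sum_xu_n(x)\big({\bf 1}_{\omega(x)=a}-\mu(a)\big).
\]
Its variance is at most $I_n$ under both $P$ and $Q_X$. Its mean is $0$ under $P$ and at least $(\nu(a)-\mu(a))Y_n'$ under $Q_X$. For small $c'>0$, therefore, $P(U_n>c'I_n)\to0$ while $\liminf Q(U_n>c'I_n)>0$. By Lemma \ref{lem:basic} the measures are singular.
\end{proof}

\subsection{Exponential intersection tails}
The two paths may visit their common vertices in different orders. However, two vertices visited in opposite orders produce a closed path, and long closed paths are exponentially unlikely when $\rho<1$.

Call a rectangle of times $[t,t+a]\times[s,s+b]$, with $a,b\ge0$, a {\bf loop} if $X_t=X'_{s+b}$ and $X_{t+a}=X'_s$. It is spanned by the pairs $(t,s+b)$ and $(t+a,s)$, and its size is $a+b+1$. A {\bf chain} is a sequence of loops, each lying strictly after the previous one in both coordinates.

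\begin{claim}\label{cl:chain}
Let $F$ be a set of $k$ pairs $(t,s)$ with $X_t=X'_s$, whose first coordinates are distinct. Then there is a chain of total size at least $k/3$ whose loops are spanned by members of $F$.
\end{claim}

\begin{proof}
Two members of $F$, possibly equal, span a loop unless one is strictly smaller than the other in both coordinates. Let $u,w\in F$ span a loop $[t,t+a]\times[s,s+b]$ of the largest possible size $n$. A member of $F$ that spans a loop with $u$ or $w$ has its first coordinate in $(t-n,t+a+n)$, so there are at most $3n$ such members. Every other member lies strictly before the rectangle in both coordinates, or strictly after it in both. Apply induction to these two groups.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thm:any}]
By supermultiplicativity, $M^n(o,o)\le\rho^n$. All row sums and column sums of the kernel $M^a(y,z)M^b(z,y)$ equal $M^{a+b}(o,o)$, so its norm on $\ell^2(V)$ is at most $\rho^{a+b}$. Hence, for any starting points $x,x'$, the expected number of loops with given $a$ and $b$ is
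\[
\sum_{y,z}\GG(x,y)\,M^a(y,z)M^b(z,y)\,\GG(x',z)\le\II\rho^{a+b}.
\]
Fix $\lambda>0$ with $e^\lambda\rho<1$. Applying the Markov property at the end of each loop gives
\[
\E\sum_{\text{chains of $j$ loops}}e^{\lambda\,(\text{total size})}\le C^j .
\]
Let $N$ be the supremum of the number of loops in a chain. A subsequence of a chain is a chain, so $\E\binom Nj\le C^j$, and $N$ has an exponential tail. By Claim \ref{cl:chain},
\[
\prob\big(|[X]\cap[X']|\ge k\big)\le\prob(N>\eta k)+\sum_{j\le\eta k}C^je^{-\lambda k/3}.
\]
For small $\eta>0$ this decays exponentially in $k$. Now apply Lemma \ref{lem:basic}.
\end{proof}

\subsection{Heat kernel bounds}
The following estimates are standard. We recall the proof because $M$ need be neither symmetric nor irreducible.

\begin{lemma}\label{lem:heat}
Let $M$ be doubly stochastic. If $\vol(r)\ge cr^d$, then $M^n(x,y)\le Cn^{-d/2}$. If $\vol(r)\ge\exp(c(\log r)^{4/3})$ for large $r$, then $M^n(x,y)\le C\exp(-c(\log n)^{4/3})$.
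\end{lemma}

\begin{proof}
Let $r(v)=\min\{r:\vol(r)\ge v\}$. Every finite $F\subset V$ has at least $c|F|/r(2|F|)$ boundary edges. This is the inequality of Coulhon and Saloff-Coste, in the form of \cite[Lemma 10.46]{LP}, if $\Aut(G)$ is unimodular; otherwise $G$ is nonamenable \cite{SW}. Put $f=M^n(o,\cdot)$ and $a_n=\|f\|_2^2$. By double stochasticity and our normalizations,
\[
a_n-a_{n+1}=\frac12\sum_{x,x',y}M(x,y)M(x',y)(f(x)-f(x'))^2\ge c\sum_{x\sim y}(f(x)-f(y))^2.
\]
The function $f_1=(f-a_n/4)_+$ is supported on at most $4/a_n$ vertices, and $\|f_1\|_2^2\ge a_n/2$. Applying the isoperimetric inequality to the level sets of $f_1^2$, and then Cauchy--Schwarz, gives
$a_n-a_{n+1}\ge c\,a_n/r(8/a_n)^2$.
Our hypotheses give $r(v)\le Cv^{1/d}$ and $r(v)\le\exp(C(\log v)^{3/4})$ respectively, so $a_n$ obeys the asserted bound. So does its analogue $a_n^*$ for the transpose of $M$. Finally, $M^{n+k}(x,y)\le(a_na_k^*)^{1/2}$.
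\end{proof}

\section{Distinguishability under polynomial growth}\label{sec:poly}

In this section $G$ has polynomial growth. By the theorems of Gromov \cite{Gr} and Trofimov \cite{Tr}, $H$ has a compact open normal subgroup with a finitely generated, virtually nilpotent quotient $\Gamma$. By the Bass--Guivarc'h formula, $\vol(r)\asymp r^d$ for an integer $d\ge1$, and $\Gamma$ is virtually $\Z^d$ when $d\le3$. The group $H$ and its open subgroups are unimodular. So mass transport applies \cite[Chapter 8]{LP}: the row sums of an invariant nonnegative kernel on an orbit equal its column sums. In particular, $M$ is doubly stochastic.

\subsection{Height functions and the Green function}
We build height functions by averaging. For each $r$ choose $r'\in[3r,4r]$ with $\vol(r'+1)\le(1+C/r)\vol(r')$. Let $\gamma_r$ have the normalized Haar measure on $\{\gamma\in H:\gamma o\in B(r')\}$, so that $\gamma_ro$ is uniform in $B(r')$. The total variation distance between the laws of $\gamma_rg$ and $\gamma_r$ is at most $C/r$ when $\dist(o,go)\le1$, and hence tends to $0$ for every $g\in H$. Consequently, if $u:V\to\R$ is Lipschitz, every subsequential pointwise limit of
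\begin{equation}\label{eq:avg}
h_r(x)=\E\big[u(\gamma_rx)-u(\gamma_ro)\big]
\end{equation}
is a height function. If $M$ is irreducible, we may take $u=\log f$ for any $f>0$ with $Mf\le f$. Indeed, $f(x)\ge M^n(x,y)f(y)$ for all $n$, so $\log f$ is Lipschitz.

\begin{lemma}\label{lem:height}
We have $\rho<1$ if and only if $\E e^{h(X_1)}<1$ for some height function $h$. Both conditions hold if $M$ is not irreducible.
\end{lemma}

\begin{proof}
The ``if'' part follows from $M^n(o,o)\le\E e^{h(X_n)}=(\E e^{h(X_1)})^n$.

Suppose that $M$ is irreducible and $\rho<1$, and fix $z\in(1,1/\rho)$. The function $f=\sum_nz^nM^n(\cdot,o)$ is finite and positive, and $Mf\le f/z$. With $u=\log f$ in \eqref{eq:avg}, Jensen's inequality gives $\E e^{h_r(X_1)}\le1/z$. By Fatou's lemma the same holds for a subsequential limit.

Suppose that $M$ is not irreducible. Let $F(x)$ be the set of vertices that the walk can reach from $x$, including $x$, and this time put
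\[
a_r=\sum_{y\sim o}\big|(F(o)\triangle F(y))\cap B(r)\big|,\qquad
h_r(x)=\frac{|F(x)\cap B(r)|-|F(o)\cap B(r)|}{a_r}.
\]
The sequence $a_r$ is nondecreasing, eventually positive and polynomially bounded. So along a subsequence $a_{r+k}/a_{r-k}\to1$ for every $k$. Each set $F(x)\triangle F(x')$ is covered by finitely many translates of the sets $F(o)\triangle F(y)$, $y\sim o$. Hence, along this subsequence, $h_r(x)-h_r(x')$ is bounded, and it changes by $o(1)$ if the center of $B(r)$ in the numerator is moved to another fixed vertex. A further subsequence therefore converges to a height function $h$.

If $M(x,y)>0$, then $F(y)\subseteq F(x)$ and $h(y)\le h(x)$. For $y\sim o$ the sets $F(o)$ and $F(y)$ are nested, so $\sum_{y\sim o}|h(y)|=1$. Thus some transition strictly decreases $h$, and $\E e^{h(X_1)}<1$.
\end{proof}

\begin{lemma}\label{lem:green}
If the walk is transient and $\rho=1$, then $\GG(x,y)\ge e^{-o(\dist(x,y))}$ as $\dist(x,y)\to\infty$.
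\end{lemma}

\begin{proof}
By Lemma \ref{lem:height}, $M$ is irreducible. Take $f=\GG(\cdot,o)$ and $u=\log f$ in \eqref{eq:avg}. The ratios $q(y)=f(\gamma_ry)/f(\gamma_ro)$ satisfy $\sum_yM(o,y)q(y)\le1$, so
\[
\sum_yM(o,y)e^{h_r(y)/2}\le\E\sum_yM(o,y)\sqrt{q(y)}
\le1-\frac12\,\E\sum_yM(o,y)\big(\sqrt{q(y)}-1\big)^2 .
\]
The last expectation tends to $0$, since otherwise a subsequential limit of $h_r/2$ would show that $\rho<1$. As $u$ is Lipschitz, it follows that $\sum|u(x)-u(y)|$, taken over the edges inside $B(3r)$, is $o(r^d)$.

Join each pair of vertices at distance at most $2r$ by a uniformly chosen geodesic. By mass transport, the expected number of these geodesics through a given vertex is at most $(2r+1)\vol(2r)$. Therefore
\[
\sum_{x,y\in B(r)}|u(x)-u(y)|=o(r^{2d+1}).
\]
If $|u(x)-u(o)|\ge\eps r$ for some $x\in B(r/2)$, the Lipschitz property makes this sum at least $c(\eps)r^{2d+1}$. Hence $u(x)=o(\dist(o,x))$, and transitivity finishes the proof.
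\end{proof}

\subsection{Walks with spectral radius one}
As in the treatment of simple random walk in \cite{BP}, we look for a ball of which the trail covers a fixed proportion. With no invariance principle available, we construct the covering greedily.

\begin{lemma}\label{lem:cover}
Let the walk be transient, with $\rho=1$. There is $\delta>0$ with the following property. For every $n\ge1$ there is $C_n$ such that for arbitrarily large $r$, with $v=\vol(2r)$,
\[
\prob\big(X\text{ visits at least $\delta v$ vertices of $B(2r)$ by time }C_nv\big)\ge e^{-6v/n}.
\]
\end{lemma}

\begin{proof}
Since $\Gamma$ is infinite and virtually nilpotent, some open subgroup $H_0\le H$ of finite index has a continuous homomorphism $\chi$ onto $\Z$. It vanishes on compact subgroups, so it defines a function $\chi$ on $V_0=H_0o$. Every vertex is within a bounded distance of $V_0$. Choose $\delta>0$ with $|V_0\cap B(r)|\ge4\delta\vol(2r)$ for all $r$.

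Fix $n$. A {\em block} is the walk from a vertex $z\in V_0$, stopped on reaching a vertex $y\in V_0$ with $|\chi(y)-\chi(z)|\ge a$. By irreducibility and transitivity, the walk from any vertex has probability at least $c(a)>0$ of visiting, in a bounded time, two vertices of $V_0$ whose $\chi$-values differ by at least $2a$. So blocks are finite, and $[X]\cap V_0$ is infinite. Choose $a$ so large that, with probability at least $3/4$, a block visits at least $2n$ vertices of $V_0$ before it stops. Call such a block {\em good} if moreover $\chi(y)\ge\chi(z)+a$, it lasts at most $L$ steps, and it stays within distance $L$ of $z$. Replacing $\chi$ by $-\chi$ if necessary and taking $L$ large, a block is good with probability at least $1/4$.

Let $J$ be large and $r=JL$. A {\em run} consists of $J$ consecutive good blocks, and has probability at least $4^{-J}$. The starting values of $\chi$ increase by at least $a$ from block to block, so no vertex is counted in more than two blocks. A run thus visits at least $Jn$ vertices of $V_0$. Let $T_z$ be the first $Jn$ of them, for the walk from $z$ conditioned to make a run. By mass transport on $V_0$, every $A\subset V_0$ satisfies
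$\sum_{z\in V_0}\E|T_z\cap A|=Jn|A|$.
If $|A|\le\delta v$, some $z\in V_0\cap B(r)$ therefore has $\E|T_z\cap A|\le Jn/4$, and then
\begin{equation}\label{eq:new}
\prob\big(|T_z\setminus A|\ge Jn/2\big)\ge1/2 .
\end{equation}

By Lemma \ref{lem:green} there are $\ell$ and $t_0$ such that the walk hits any prescribed vertex within distance $\ell$ by time $t_0$ with probability at least $e^{-\ell/(4L)}$. So for $r\ge\ell$ it hits any prescribed vertex within distance $3r$ by time $4rt_0$ with probability at least $e^{-J}$.

Now proceed in rounds. Let $A$ be the set of vertices of $V_0\cap B(2r)$ visited so far. If $|A|<\delta v$, ask the walk to travel to a vertex $z$ as in \eqref{eq:new}, and then to make a run that adds at least $Jn/2$ vertices to $A$. The run stays in $B(2r)$. Given the past, a round succeeds with probability at least $\frac12(4e)^{-J}\ge e^{-3J}$. Since $Jn\le v$, at most $2v/(Jn)$ rounds are needed, and their total duration is at most $C_nv$.
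\end{proof}

\begin{proof}[Proof of part (1) of Theorem \ref{thm:main}]
By Theorem \ref{thm:any}, it remains to prove singularity when the walk is transient and $\rho=1$. We may assume $\alpha\le1$. Fix $n$, let $r\to\infty$ as in Lemma \ref{lem:cover}, and put $T=e^{8v/n}$. The interval $[0,T]$ contains at least $e^{7v/n}$ disjoint intervals of length $C_nv$. Also, $\E\max_{t\le T}\dist(o,X_t)^\alpha\le CT$. So, with probability tending to $1$, the trail covers at least $\delta v$ vertices of some ball of radius $2r$ centered in $B(T^{2/\alpha})$.

Choose $a\in\Omega$ with $\nu(a)>\mu(a)$. Let $A_r$ be the event that in one of these balls the frequency of $a$ exceeds $\mu(a)+\delta(\nu(a)-\mu(a))/2$. Then $Q(A_r)\to1$. By Hoeffding's inequality,
\[
P(A_r)\le C\exp\Big(\frac{16dv}{\alpha n}-cv\Big),
\]
where $c$ does not depend on $n$. If $n$ is large, then $P(A_r)\to0$.
\end{proof}

\subsection{The critical dimension}

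\begin{proof}[Proof of part (2) of Theorem \ref{thm:main}]
Let $d\ge4$, and take $h$ from Lemma \ref{lem:height}. The increments of $h(X_t)$ are i.i.d., with mean $m<0$ and finite variance. Let $s\le t$ and $t\ge2$. If $X_t=X'_s$, then along one of the two halves of $X[0,t]$, or along $X'[0,s]$, the increment of $h$ differs from its mean by at least $|m|(t-s)/3$. Apply Chebyshev's inequality to that piece, and Lemma \ref{lem:heat} to a half of $X[0,t]$ different from it. (If the deviating piece is the second half, fix its endpoint and sum over its starting point by mass transport.) This gives
\[
\prob(X_t=X'_s)\le Ct^{-d/2}\min\{1,\,t/(t-s)^2\}.
\]
Hence $\II\le C+C\sum_{t\ge2}t^{(1-d)/2}<\infty$.

Let $d\le3$. Since $\Gamma$ is virtually $\Z^d$, the group $H$ acts properly on $\R^d$ by isometries $g\cdot x=\pi(g)x+b(g)$. The matrix $T=\E\pi(g_1)$ is a contraction, so we can write $\E b(g_1)=m+(I-T)w$ with $Tm=m$. By strict convexity, $\pi(g_1)m=m$ almost surely. Thus $g_1\cdots g_t\cdot w-tm$ is a martingale whose increments are bounded in $L^2$.

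For each $t\in[n,2n)$, the point $g_1\cdots g_t\cdot w$ therefore lies, with probability at least $1/2$, within distance $C\sqrt n$ of the segment $[nm,2nm]$. By properness, $X_t$ then lies in a fixed set of at most $Cn^{(d+1)/2}\le Cn^2$ vertices. By Cauchy--Schwarz, $\sum_x\big(\sum_{n\le t<2n}M^t(o,x)\big)^2\ge c$. Summing over $n=2^k$ gives $\II=\infty$.
\end{proof}

\begin{proof}[Proof of parts (1) and (2) of Theorem \ref{thm:zd}]
Take $H=\Z^d$. Height functions are linear, so (a) is equivalent to $\rho<1$ by Lemma \ref{lem:height}. By Plancherel's theorem, $\II=\lim_{z\uparrow1}(2\pi)^{-d}\int|1-z\varphi|^{-2}$. Fatou's lemma and the inequality $|1-z\varphi|\ge z|1-\varphi|$ show that (b) is equivalent to $\II<\infty$. Now apply parts (1) and (2) of Theorem \ref{thm:main}.
\end{proof}

\section{Graphs of superpolynomial growth}\label{sec:hide}

The main work of this section is the following proposition.

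\begin{proposition}\label{prop:hide}
Let $M$ be doubly stochastic, and suppose that for some $\beta\in(0,1)$,
\[
\sup_{x,y}M^n(x,y)\le C\exp\big(-c(\log n)^{1/\beta}\big).
\]
Then the trail can be hidden.
\end{proposition}

The trail may contain arbitrarily large dense clusters. We show that they are so far apart that a second walk cannot profit from visiting many of them. Assume the hypotheses of the proposition, and put $a=(1-\beta)/5$.

For a finite nonempty set $S$, the sums $\GG(x,S)$ and $\GG(S,x)$ are at most $\sum_n\min\{1,|S|\sup M^n\}$. Therefore
\begin{equation}\label{eq:pot}
\GG(x,S),\ \GG(S,x)\le\exp\big(C(1+\log|S|)^\beta\big).
\end{equation}
In particular, the $k$-th largest entry of a row or column of $\GG$ is at most $k^{-1+o(1)}$. So for small $c$ the symmetric kernel $\kappa(x,y)=c\,(\GG(x,y)+\GG(y,x))^{1/(1-a)}$ has row sums at most $1/2$. Let $D(x,y)$ be the infimum of $-\sum_i\log\kappa(x_{i-1},x_i)$ over all sequences $x=x_0,\dots,x_k=y$, $k\ge0$. This is a metric, and $\sum_ye^{-D(x,y)}\le\sum_k2^{-k}=2$. Writing $B_D$ for its closed balls, we have
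\begin{equation}\label{eq:metric}
|B_D(x,s)|\le2e^s,\qquad \GG(x,y)\le Ce^{-(1-a)D(x,y)}.
\end{equation}

The {\bf level} $\lev(x)$ of a vertex $x\in[X]$ is the largest integer $r\ge0$ with
\[
|[X]\cap B_D(x,r)|\ge e^{(1-3a)r}.
\]
By \eqref{eq:pot}, Markov's inequality and Borel--Cantelli, all levels are almost surely finite. Call a finite set $Y$ {\bf $r$-sparse} if $|Y\cap B_D(y,s)|\le e^{(1-3a)(s+r+1)}$ for all $y\in Y$ and $s\ge0$. Let $Y^s=\{x:D(x,Y\cup\{o\})\le s\}$.

\begin{lemma}\label{lem:sparse}
If $Y$ is $r$-sparse and $s\ge r\ge1$, then $\sup_x\GG(x,Y^s)\le\exp(Cs^\beta)$.
\end{lemma}

\begin{proof}
The ball about $o$ is handled by \eqref{eq:pot}. Let $U$ be the union of the balls $B_D(y,s)$, $y\in Y$. By the strong Markov property, it suffices to bound $\GG(x,U)$ for $x\in U$. For such $x$,
\[
|U\cap B_D(x,u)|\le2e^s\,e^{(1-3a)(u+2s+r+1)}\le Ce^{4s+(1-3a)u}.
\]
By \eqref{eq:metric}, the part of $U$ outside $B_D(x,2s/a)$ contributes at most $C\sum_{u\ge2s/a}e^{4s-2au}\le C$. For the remaining part use \eqref{eq:pot}.
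\end{proof}

A {\bf tour} is a sequence $x_1,\dots,x_n$ of distinct vertices of $[X]$. Its length is $\sum_{i=1}^nD(x_{i-1},x_i)$, where $x_0=o$.

\begin{lemma}\label{lem:tour}
Let $E_r$ be the event that for some $n\ge1$ there is a tour of $n$ vertices, all of level $r$, with length at most $r^3n$. Then $\prob(E_r)\le e^{-r}$ for all large $r$.
\end{lemma}

\begin{proof}
Put $\lambda=\exp(-C_1r^\beta)$ and $\psi(s)=\exp(-C_1(s+r)^\beta)$. By Lemma \ref{lem:sparse}, we can choose $C_1$, independently of $r$, so that for all $x$ and all $r$-sparse $Y$,
\[
\lambda\,\GG(x,Y^{2r})\le\frac12,\qquad \sum_y\GG(x,y)\,\psi\big(D(y,Y\cup\{o\})\big)\le\frac14 .
\]
Let $N_Y[s,t)$ be the number of times in $[s,t)$ at which $X$ is in $Y^{2r}$. Expanding in powers of $\lambda$ and using the Markov property, as in Khasminskii's lemma, gives
\begin{equation}\label{eq:khas}
\E_x(1+\lambda)^{N_Y[0,\infty)}\le2,\qquad
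\E_x\sum_{t\ge0}(1+\lambda)^{N_Y[0,t)}\psi\big(D(X_t,Y\cup\{o\})\big)\le\frac12 .
\end{equation}
For times $t_1<\dots<t_m$ put $t_{m+1}=\infty$, $Y_j=\{X_{t_1},\dots,X_{t_j}\}$ and $d_j=D(X_{t_j},Y_{j-1}\cup\{o\})$. Define
\[
W_m=\sum_{t_1<\dots<t_m}{\bf 1}\{Y_m\text{ is $r$-sparse}\}\prod_{j=1}^m\psi(d_j)\,(1+\lambda)^{N_{Y_j}[t_j,t_{j+1})}.
\]
Subsets of sparse sets are sparse. Applying \eqref{eq:khas} at the times $t_m,\dots,t_1$ in turn yields $\E W_m\le2\cdot2^{-(m-1)}\cdot\frac14=2^{-m}$. It is therefore enough to show that on $E_r$ we have $W_m\ge e^r$ for some $m\ge1$.

Let $x_1,\dots,x_n$ be a tour as in $E_r$, with length $L$, and put $w=\lceil e^{(1-3a)r}/2\rceil$. Choose a maximal family of disjoint sets $A_1,\dots,A_m$ of size $w$, each contained in $[X]\cap B_D(x_i,r)$ for some $i$; call this $x_i$ its center. By maximality, every ball $B_D(x_i,r)$ contains at least $w$ points of $\bigcup_jA_j$. Each point lies in at most $2e^r$ of these balls. Thus $nw\le2e^rmw$, and
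\[
L\le2r^3e^rm.
\]
Let $t_j$ be the hitting time of $A_j$, and relabel so that $t_1<\dots<t_m$. The set $Y_m$ is $r$-sparse, because each of its points is within distance $r$ of a vertex of level $r$. Every point of $A_j$ lies in $Y_j^{2r}$ and is visited at time $t_j$ or later. Hence $\sum_jN_{Y_j}[t_j,t_{j+1})\ge mw$.

Suppose that $i$ of the numbers $d_j$ are at least $s>2r$. The corresponding centers, together with $o$, have mutual distances at least $s-2r$, so $L\ge i(s-2r)$. The $i$-th largest of the $d_j$ is therefore at most $2r+L/i$. Since $\beta=1-5a$, for large $r$ we get
\[
\sum_{j=1}^m(d_j+r)^\beta\le m(3r)^\beta+\frac{m}{1-\beta}\Big(\frac Lm\Big)^\beta\le me^{(1-4a)r}.
\]
It follows that $\log W_m\ge m\big(w\log(1+\lambda)-C_1e^{(1-4a)r}\big)\ge r$ for large $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hide}]
Choose $r_0$ such that $\sum_{r\ge r_0}r^{-2}\le a$ and, with positive probability, no $E_r$ with $r\ge r_0$ occurs. We work on this event. Deleting vertices from a tour does not increase its length. So a tour $x_1,\dots,x_k$ of length $L$ has at most $L/r^3$ vertices of each level $r\ge r_0$, and $\sum_i\lev(x_i)\le r_0k+aL$. By \eqref{eq:metric},
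\[
\prod_{i=1}^k\GG(x_{i-1},x_i)\le e^{\lev(o)}(Ce^{r_0})^k\prod_{i=1}^ke^{-(1-2a)D(x_{i-1},x_i)-\lev(x_{i-1})}.
\]
The definition of the level gives, for every $x\in[X]$,
\[
\sum_{y\in[X]}e^{-(1-2a)D(x,y)}\le2e^{\lev(x)}+\sum_{s>\lev(x)}e^{(1-3a)s-(1-2a)(s-1)}\le Ce^{\lev(x)}.
\]
Hence the sum of $\prod_i\GG(x_{i-1},x_i)$ over all tours with $k$ vertices is at most $e^{\lev(o)}C_2^k$, with $C_2$ deterministic. Ordering a finite set by the first visits of $X'$, we obtain
\[
\E\big[\zeta^{|[X]\cap[X']|}\mid X\big]
=\sum_{F\subset[X]\text{ finite}}(\zeta-1)^{|F|}\,\prob(F\subset[X'])
\le e^{\lev(o)}\sum_{k\ge0}\big(C_2(\zeta-1)\big)^k .
\]
This is finite for $\zeta<1+1/C_2$, and Lemma \ref{lem:basic} applies.
\end{proof}

\begin{proof}[Proof of part (3) of Theorem \ref{thm:zd}]
Fix $\gamma\in(\beta,1)$. At each step choose $k\ge1$ with probability proportional to $\exp(-k^\gamma)$, and jump by a uniform element of $[-e^k,e^k]^d\cap\Z^d$. This walk is symmetric and has the required moment. For $k=\lceil(\frac12\log n)^{1/\gamma}\rceil$, the first $n$ steps include a jump of type $k$ except with probability $e^{-c\sqrt n}$. Thus $M^n(x,y)\le e^{-c\sqrt n}+e^{-k}$, also for the lazy walk, and Proposition \ref{prop:hide} applies.
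\end{proof}

\begin{proof}[Proof of part (3) of Theorem \ref{thm:main} and of Corollary \ref{cor:bounded}]
Part (3) follows from Proposition \ref{prop:gap} below, Lemma \ref{lem:heat}, and Proposition \ref{prop:hide} with $\beta=3/4$.

For the corollary, let $G$ have polynomial growth and let the steps be bounded. If $\E h(X_1)\ne0$, then $\E e^{\theta h(X_1)}<1$ for a small $\theta$ of the appropriate sign. Conversely, $\E e^{h(X_1)}<1$ implies $\E h(X_1)<0$. By Lemma \ref{lem:height}, having a drift is thus equivalent to $\rho<1$, and Theorem \ref{thm:main} applies. Simple random walk on $G$ has no drift, by mass transport.
\end{proof}

\section{A lower bound on superpolynomial growth}\label{sec:gap}

This section is independent of the previous ones, and its notation is local.

\begin{proposition}\label{prop:gap}
There is $c>0$ such that every connected, locally finite, transitive graph that does not have polynomial growth satisfies $\vol(R)\ge\exp(c(\log R)^{4/3})$ for all large $R$.
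\end{proposition}

Fix a small $c$, put $D=c(\log R)^{1/3}$, and suppose that $\vol(R)\le R^D$ for arbitrarily large $R$. We fix a sufficiently large such $R$ and prove that the growth is polynomial. By submultiplicativity it is already subexponential.

A {\bf frame} $(H,S)$ consists of an open subgroup $H\le\Aut(G)$ and a finite symmetric set $S$ that generates $H$ together with the stabilizer $K=H_o$. We require $|S|\le(\log R)^2$. Let $|g|_S$ be the least $n$ with $g\in K(SK)^n$, and let $\vol_S(r)=|\{go:|g|_S\le r\}|$. We write $H'\prec H$ if $H'$ is reached from $H$ through a finite descending sequence of compactly generated open subgroups, each of which either has finite index in the previous one, or is normal in it with abelian quotient.

\begin{lemma}\label{lem:step}
There is an absolute constant $C_0$ such that the following holds with $\Lambda=e^{C_0D^2}=R^{o(1)}$. Let $(H,S)$ be a frame with $H$ noncompact and $So\subset B(R^{1/2})$. Then there is a frame $(H',S')$ with $H'\prec H$, with $|s|_S\le\Lambda$ for all $s\in S'$, and with
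\[
\vol_S(2\Lambda r)\ge R^{1/100}\vol_{S'}(r)\qquad\text{for }R^{1/40}\le r\le R^{1/20}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Start from $\Aut(G)$, with a set $S$ such that $So$ is the set of neighbors of $o$. Put $i=\lfloor100D\rfloor+1$. If $c$ is small, then $(2\Lambda)^i\le R^{1/40}$. Unless we meet a compact group, we can apply Lemma \ref{lem:step} $i$ times and obtain
\[
\vol(R)\ge\vol\big((2\Lambda)^iR^{1/40}\big)\ge R^{i/100}>R^D,
\]
a contradiction. So $H\prec\Aut(G)$ for some compact $H$.

Going up the sequence from $H$, we show that each of its groups $L$ has a compact open normal subgroup $W$ with $L/W$ virtually nilpotent. Suppose that the subgroup $L'$ just below $L$ has such a subgroup $W'$. If $L'$ has finite index, let $W$ be the intersection of the finitely many conjugates of $W'$. If $L'$ is normal with abelian quotient, let $W$ be the preimage of the largest finite normal subgroup of $L'/W'$. This is the largest compact normal subgroup of $L'$, so it is normal in $L$. In both cases $L/W$ is finitely generated, elementary amenable and of subexponential growth. Such a group is virtually nilpotent, by Chou's extension \cite{Ch} of the Milnor--Wolf theorem. For $L=\Aut(G)$, this shows that $G$ has polynomial growth.
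\end{proof}

It remains to prove Lemma \ref{lem:step}. Write $|g|=|g|_S$, $m=|S|$ and $\eps=R^{-1/9}$.

\subsection{An almost invariant subspace}
Let $\xi=ksk'$, where $s$ is uniform in $S$, the elements $k,k'$ are Haar distributed in $K$, and all three are independent. Let $Z_n$ be a product of $n$ independent copies of $\xi$. The graph on $Ho$ with edges $\{go,gso\}$ is infinite, connected and of subexponential growth. By \cite{SW}, $H$ is amenable and unimodular, so the Markov chain $Z_no$ has a symmetric kernel.

By a theorem of Lee and Peres \cite[Theorem 3.1]{LeeP}, a symmetric chain of this kind, invariant under a closed, amenable, unimodular transitive group, has a nonconstant harmonic map into a real Hilbert space that is equivariant for an affine isometric action. Translate and scale this map, and let $b(g)$ be the image of $go$. We obtain an orthogonal representation $\pi$ of $H$ with
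\[
b(gh)=b(g)+\pi(g)b(h),\qquad b|_K=0,\qquad \E b(\xi)=0,\qquad \E\|b(\xi)\|^2=1 .
\]
In particular $\|b(g)\|\le\sqrt m\,|g|$. We restrict to the closed span of $b(H)$, on which $\pi$ is continuous.

The next claim is a quantitative form of Ozawa's argument \cite{Oz}, whose entropy estimate goes back to Erschler and Karlsson \cite{EK}. For graphs of polynomial growth, a linear bound on the dimension of the space of Lipschitz harmonic functions is given in \cite{Dim}.

\begin{claim}\label{cl:proj}
There is an orthogonal projection $\Pi$ of rank $k\le120D$ that commutes with $\pi(K)$ and satisfies
\begin{equation}\label{eq:proj}
\|\pi(g)\Pi-\Pi\pi(g)\|\le\eps|g|\quad(g\in H),\qquad \E\|\Pi b(\xi)\|^2\ge1/2 .
\end{equation}
Its range is spanned by vectors $\Pi b(g)$ with $go\in B(R)$.
\end{claim}

\begin{proof}
The entropy $\Ent_n$ of $Z_no$ is at most $D\log R$ for $n\le R^{1/2}$. So some $n\in[R^{1/4},R^{1/2}]$ has $\Ent_n-\Ent_{n-1}\le5D/n$. Let $\Sigma_t=\E\, b(Z_t)\otimes b(Z_t)$ and $TB=\E\,\pi(\xi)B\pi(\xi)^{-1}$. Since $b(Z_t)$ is a martingale, $\Sigma_t=\sum_{j<t}T^j\Sigma_1$. The operator $A=\Sigma_n/n$ is positive, has finite rank and trace $1$, and commutes with $\pi(K)$. In the Hilbert--Schmidt norm,
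\[
\frac1m\sum_{s\in S}\|\pi(s)A-A\pi(s)\|_{HS}^2=2\langle A-TA,A\rangle
=\frac2n\langle\Sigma_1-T^n\Sigma_1,A\rangle\le\frac2n .
\]
Put $a=1/(60D)$. At most $2/a$ eigenvalues of $A$ exceed $a/2$, so the spectrum misses an interval of length $a^2/6$ inside $(a/2,a)$. Let $\Pi$ be the spectral projection above this interval. Comparing matrix entries in an eigenbasis of $A$ gives
\[
\|\pi(s)\Pi-\Pi\pi(s)\|\le6a^{-2}\sqrt{2m/n}\le\eps\qquad(s\in S).
\]
This proves everything except the second inequality in \eqref{eq:proj}.

Let $p_s$ and $q$ be the laws of $sZ_{n-1}o$ and $Z_no$. The average over $s\in S$ of the relative entropy $\KL(p_s|q)$ is the mutual information of $Z_1$ and $Z_no$, which equals $\Ent_n-\Ent_{n-1}$. Fix $s$ with $(I-\Pi)b(s)\ne0$. Let $v$ be the unit vector in this direction, and put $f(go)=\langle b(g),v\rangle$. Under $q$, the function $f$ has mean $0$ and second moment $n\langle Av,v\rangle\le na$. Under $p_s$, it has mean $\|(I-\Pi)b(s)\|$ and second moment at most
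\[
m+n\langle\pi(s)A\pi(s)^{-1}v,v\rangle\le m+n\big(a+\sqrt{2m/n}\big)\le2na .
\]
By Cauchy--Schwarz and the inequality $\sum(\sqrt p-\sqrt q)^2\le\KL(p|q)$,
\[
\|(I-\Pi)b(s)\|^2=\Big(\sum f\,(p_s-q)\Big)^2\le2\KL(p_s|q)\sum f^2(p_s+q)\le6na\KL(p_s|q).
\]
Averaging over $s$ gives $\E\|(I-\Pi)b(\xi)\|^2\le30aD=1/2$.
\end{proof}

\subsection{Passing to a smaller subgroup}
We now adapt the commutator argument of \cite{ST}. Put $\theta(g)=\|(\pi(g)-I)\Pi\|$. This function is symmetric and subadditive. With $[g,h]=g^{-1}h^{-1}gh$, we have
\begin{gather}
\theta(wgw^{-1})\le\theta(g)+2\eps|w|,\qquad
\theta([g,h])\le2\theta(g)\theta(h)+2\eps(|g|+|h|),\label{eq:comm}\\
\|\Pi b(gh)-\Pi b(g)-\Pi b(h)\|=\|\Pi(\pi(g)-I)b(h)\|\le\theta(g)\sqrt m\,|h| .\label{eq:add}
\end{gather}
The first inequality in \eqref{eq:comm} follows directly from \eqref{eq:proj}. For the second, write $\theta([g,h])=\|(BB'-B'B)\Pi\|$ with $B=\pi(g)-I$ and $B'=\pi(h)-I$, and insert $\Pi+(I-\Pi)$ between the factors.

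Let $K'=\{g\in K:\theta(g)=0\}$. By the last assertion of Claim \ref{cl:proj}, this subgroup contains the stabilizer in $K$ of $k$ vertices of $B(R)$. So it is open, and $[K:K']\le\vol(R)^k$. Put $N=\lfloor(\log R)^2/3\rfloor$. The number of cosets $gK'$ with $g\in H$ and $go\in B(R)$ is at most $\vol(R)^{k+1}<2^N$. This allows a counting argument that goes back to Milnor.

\begin{claim}\label{cl:milnor}
There are no $y_1,\dots,y_N\in H$ with $|y_i|\le\Lambda$ and $y_i\notin\gen{K',y_1,\dots,y_{i-1}}$ for all $i$.
\end{claim}

\begin{proof}
The $2^N$ products $y_N^{e_N}\cdots y_1^{e_1}$, $e_i\in\{0,1\}$, would lie in distinct left cosets of $K'$, as one sees by cancelling common factors on the left. Each of them moves $o$ by at most $N\Lambda R^{1/2}\le R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
{\em A subgroup of finite index.} Partition the contractions of the range of $\Pi$ into at most $N_0=81^{k^2}$ cells of diameter at most $1/20$. Let $F_r=\{g:|g|\le r\}$. For some $r\le N_0$, the operators $\Pi\pi(g)\Pi$ meet the same cells for $g\in F_{r+1}$ as for $g\in F_r$. If $g\in F_{r+1}$ and $h\in F_r$ share a cell, then $\theta(h^{-1}g)\le1/20+\eps(2r+1)\le1/10$. Thus $F_{r+1}\subset F_rU_0$, where
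\[
U_0=\{u\in H:|u|\le L_0,\ \theta(u)\le1/10\},\qquad L_0=2N_0+1 .
\]
By induction, $H=F_r\gen{U_0}$. The set $U_0$ is compact and symmetric, and contains $K'$. So $\gen{U_0}$ is open and has finite index.

{\em Commutators.} Put $J=\lceil\log_2\log R\rceil$ and $L_j=(2N+4)^jL_0$. Choose $C_0$ so that $L_{J+1}\le\Lambda$; this is possible since $J\log(2N+4)=o(D^2)$. Let $j\le J$, and suppose that $U_j\subset F_{L_j}$ is compact and symmetric and contains $K'$. For $0\le i\le N$ define
\[
Y_i=\big\{wyw^{-1}:\ w\in U_j^{\,i},\ \ y\in K'\text{ or }y=[u,u']\text{ with }u,u'\in U_j\big\},
\]
and set $U_{j+1}=Y_N\subset F_{L_{j+1}}$. This set is again compact and symmetric and contains $K'$. By Claim \ref{cl:milnor}, $\gen{Y_i}=\gen{Y_{i+1}}$ for some $i<N$. This subgroup is normalized by $U_j$, so it equals $\gen{U_{j+1}}$, and it is normal in $\gen{U_j}$ with abelian quotient. Hence $H'=\gen{U_{J+1}}\prec H$. By Claim \ref{cl:milnor} again, $H'$ is generated by $K'$ and fewer than $N$ elements of $U_{J+1}$. These elements, their inverses and the identity form $S'$.

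Let $\theta_j=\sup_{U_j}\theta$. By \eqref{eq:comm}, $\theta_{j+1}\le2\theta_j^2+\eps\Lambda$, so $4\theta_{j+1}\le\max\{(4\theta_j)^2,8\eps\Lambda\}$. Since $4\theta_0\le0.4$ and $0.4^{2^J}\le\eps$, we get $\theta_J\le2\eps\Lambda$.

Every element of $U_{J+1}$ is a word of at most $2N+4$ letters from $U_J$. Apart from at most one letter in $K'$, the letters can be grouped into pairs $u,u^{-1}$. Apply \eqref{eq:add} along the word, and also to each product $uu^{-1}$. This gives
\begin{equation}\label{eq:small}
\|\Pi b(s)\|\le2(2N+4)^2\theta_J\sqrt m\,\Lambda\le R^{-1/10}\qquad(s\in S').
\end{equation}

{\em Disjoint translates.} Let $R^{1/40}\le r\le R^{1/20}$, $|x|\le r$ and $|h|_{S'}\le r$. Write $h$ as a product of elements of $K$ and at most $r$ elements of $S'$. By \eqref{eq:proj}, $\|\Pi b(gs)-\Pi b(g)\|\le\|\Pi b(s)\|+\eps|g|\,\|b(s)\|$. Summing over the letters and using \eqref{eq:small},
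\begin{equation}\label{eq:flat}
\|\Pi b(xh)-\Pi b(x)\|\le rR^{-1/10}+2\eps\sqrt m\,\Lambda^2r^2<1/2 .
\end{equation}
On the other hand, for $t=\lfloor R^{1/40}\rfloor$, orthogonality of martingale increments and \eqref{eq:proj} give
\[
\E\|\Pi b(Z_t)\|^2\ge t\,(2^{-1/2}-\eps t)^2\ge t/4 .
\]
So some $x\in F_t$ has $\|\Pi b(x)\|\ge\sqrt t/2$. Along a word for $x$, the vector $\Pi b$ moves by at most $\sqrt m$ per letter. Hence there are at least $\sqrt t/(2\sqrt m+2)\ge R^{1/100}$ prefixes $x_i$ for which the vectors $\Pi b(x_i)$ have mutual distances at least $1$. Since $b(g)$ depends only on $go$, \eqref{eq:flat} shows that the sets $\{x_iho:|h|_{S'}\le r\}$ are disjoint. Each has $\vol_{S'}(r)$ elements, and $|x_ih|\le2\Lambda r$.
\end{proof}

\end{document}
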